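# The Duffin–Schaeffer theorem on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$, and let $N(q)$ be the number of rational points of height $q$ on the sphere $S^d$. For an arbitrary function $\psi\ge0$, we prove that almost every point of $S^d$ lies within $\psi(q)$ of a rational point of height $q$ on $S^d$, for infinitely many $q$, if and only if $\sum N(q)\psi(q)^d$ diverges. The statement is false for $d=1$.

## 1. Introduction

Put
$$\Omega_q=\{\mathbf a/q:\ \mathbf a\in\mathbb Z^{d+1}\text{ primitive},\ |\mathbf a|=q\}\subset S^d,\qquad N(q)=|\Omega_q|.$$
We call $q$ a *height* if $N(q)>0$. For $\psi:\mathbb N\to[0,\infty)$, let $E(\psi)$ be the set of $x\in S^d$ with $\operatorname{dist}(x,\Omega_q)<\psi(q)$ for infinitely many $q$.

In Euclidean space, the measure of the corresponding set for arbitrary $\psi$ was the subject of the Duffin–Schaeffer conjecture. Pollington and Vaughan [PV] proved it in dimension at least two, and Koukoulopoulos and Maynard [KoM] in dimension one. Lang [L] asked for a metric theory of approximation on homogeneous varieties. We settle the Duffin–Schaeffer problem for spheres.

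**Theorem 1.** *Let $d\ge2$ and let $\psi:\mathbb N\to[0,\infty)$ be arbitrary. Then $E(\psi)$ has full measure if $\sum_qN(q)\psi(q)^d=\infty$, and measure zero otherwise.*

### Previous results

To my knowledge, the best earlier results are the following.

- Kleinbock and Merrill [KM] proved Theorem 1 when $q\psi(q)$ is non-increasing, and noted that monotonicity of $\psi$ suffices. There are extensions to quadrics [FKMS] and counting versions [AG, KY]. All need a monotone or regular $\psi$, so they cannot restrict the denominators to a sparse set.
- For denominators that are powers of a fixed prime, Ghosh, Gorodnik and Nevo [GGN] proved a Khintchine theorem for monotone $\psi$. It assumes divergence with an exponent strictly larger than $d$. Sardari [S] found the optimal approximation exponent in that setting, with a loss of $q^\varepsilon$.
- The variance bounds for a single height in [S, BG2] also lose $q^\varepsilon$.

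Theorem 1 removes both the monotonicity and the losses. It rests on the following bound for close pairs. Write $N(\mathcal A)=\sum_{q\in\mathcal A}N(q)$ and $c=1/100$.

**Theorem 2.** *Let $d\ge2$, $\varepsilon>0$ and $0<r\le1$. Let $Q\le Q'$ be positive integers, and let $\mathcal A\subset[Q,2Q)$ and $\mathcal B\subset[Q',2Q')$ be non-empty sets of heights. Put*
$$X=QQ',\qquad T=4r^2X,\qquad \Delta=\frac{|\mathcal A||\mathcal B|}{X},\qquad H=\frac{TQ'}{Q\Delta}.$$
*Let $\mathcal P$ count the pairs of rational points $x,y\in S^d$ with heights in $\mathcal A$ and $\mathcal B$ respectively, and with $0<|x-y|\le r$. Then $\mathcal P=0$ if $T<2$. Otherwise*
$$\mathcal P\ll_{d,\varepsilon} r^dN(\mathcal A)N(\mathcal B)\,(1+H^\varepsilon T^{-c}).$$

### Consequences

Let $d\ge2$.

1. Almost every $x\in S^d$ satisfies $\operatorname{dist}(x,\Omega_p)<p^{-1}(\log\log p)^{-1/d}$ for infinitely many primes $p$.
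2. Fix an odd prime $p$. Almost every $x$ satisfies $\operatorname{dist}(x,\Omega_q)<q^{-(d-1)/d}(\log q)^{-1/d}$ for infinitely many powers $q$ of $p$.
3. If $\psi\to0$ and $0<\alpha<d$, the $\alpha$-dimensional Hausdorff measure of $E(\psi)$ is infinite or zero according as $\sum N(q)\psi(q)^\alpha$ diverges or converges. This follows from the mass transference principle [BV].
4. For $q^{-1+\delta}\le r\le1$, the set $\Omega_q$ contains $O_{d,\delta}(N(q)^2r^d)$ pairs of distinct points within distance $r$. This is the case $\mathcal A=\mathcal B=\{q\}$ of Theorem 2. For lattice points of squarefree norm in $\mathbb Z^3$, the analogous bound was proved in [BRS] under GRH.

Theorem 1 fails on the circle. With $\zeta=(3+4i)/5$ we have $\Omega_{5^k}=\{i^m\zeta^{\pm k}\}$. Choose $k_1<k_2<\cdots$ with $\zeta^{k_j}\to1$. Put $\psi(5^{k_j})=1/j$ and $\psi=0$ elsewhere. The series diverges, but $E(\psi)\subset\{\pm1,\pm i\}$.

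### Method

The Euclidean proofs use a zero–one law of Gallagher's type. Here its role is played by the key idea of Burrin and Gröbner [BG1], which for $d=2$ goes back to Duke. Weyl sums over $\Omega_q$ are coefficients of theta series at square indices. The Shimura lift and Deligne's bound therefore give equidistribution at each individual height, and this survives any choice of $\psi$. For the use of equidistribution in place of a zero–one law, compare [BHV].

Theorem 2 starts from the counts of pairs of lattice vectors used by Siegel, Venkov and Linnik. The main work is to average these counts over arbitrary sets of heights while losing only a constant.

**Notation.** The letter $p$ denotes a prime, and $\chi$ is the non-trivial character mod 4. The functions $\mu,\tau,\sigma,\omega$ have their usual arithmetic meanings, and $e(x)=e^{2\pi ix}$. Implied constants may depend on $d$, $\varepsilon$ and parameters declared fixed. We write $X^{o(1)}$ for a quantity that is $O_\delta(X^\delta)$ for every $\delta>0$. The symbol $\mathbb E$ is the Haar mean over $\widehat{\mathbb Z}$ in each variable. For a periodic function this is the mean over a period.

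## 2. Points of one height

Define
$$s(q)=\prod_{p\mid q}\Big(1-\frac{\chi(p)}p\Big)\quad(d=2),\qquad s(q)=\prod_{p\mid q}\Big(1+\frac1p\Big)\quad(d=3),\qquad s(q)=1\quad(d\ge4).$$
It is classical that every height satisfies
$$N(q)\asymp q^{d-1}s(q).\tag{1}$$
For $d=2$ the heights are odd and $N(q)=6q\,s(q)$. For $d=3$, (1) follows from Jacobi's four-square formula. For $d\ge4$ it follows from the Hardy–Littlewood formula and Möbius inversion, since the primitive local densities are $1+O(p^{-2})$ and bounded below.

For fixed $C$, the function $\prod_{p\mid q}(1+Cp^{-1/3})$ has bounded mean over $q\le x$, as one sees by expanding it as a divisor sum. Hence its fixed powers, and those of $s^{\pm1}$, have bounded mean. By Hölder's inequality, a non-empty set $\mathcal A\subset[Q,2Q)$ of density $\delta=|\mathcal A|/Q$ satisfies
$$\delta^{\varepsilon}\ll\frac1{|\mathcal A|}\sum_{q\in\mathcal A}s(q)\ll\delta^{-\varepsilon}.\tag{2}$$

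**Lemma 3** (after [BG1]). *For a fixed homogeneous harmonic polynomial $P$ of degree $\ell\ge1$, we have $\sum_{x\in\Omega_q}P(x)=o(N(q))$ as $q\to\infty$ through heights.*

*Proof.* By symmetry we may assume that $\ell$ is even. The numbers $r_P(n)=\sum_{|\mathbf a|^2=n}P(\mathbf a)$ are the coefficients of a cusp form of weight $k=\ell+(d+1)/2$.

If $k$ is an integer, Deligne's bound gives $r_P(m^2)\ll m^{k-1+\varepsilon}$. Otherwise $k\ge7/2$, and the Shimura lift is a cusp form of weight $2k-1$. Its coefficients $A(m)$ satisfy $|r_P(m^2)|\le\sum_{j\mid m}j^{k-3/2}|A(m/j)|$, so Deligne's bound gives the same estimate. Therefore
$$\sum_{x\in\Omega_q}P(x)=\sum_{m\mid q}\mu(q/m)\,m^{-\ell}r_P(m^2)\ll q^{(d-1)/2+\varepsilon}.$$
Now use (1). ∎

## 3. Theorem 2 implies Theorem 1

The convergence case is the Borel–Cantelli lemma, so suppose that the series diverges. Decreasing $\psi$ while keeping the divergence, we may assume that:

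- $\psi$ is supported on heights;
- $\sum_{Q\le q<2Q}N(q)\psi(q)^d\le1$ for every power of two $Q$, so that $\psi\to0$;
- every non-zero value of $\psi$ is a power of two that is at most $1/2$.

A *block* is a non-empty set $\mathcal A=\{q\in[Q,2Q):\psi(q)=\Lambda/Q\}$, where $Q$ and $\Lambda$ are powers of two. After discarding blocks, we may also assume that either all blocks have $\Lambda\le1$ or all have $\Lambda>1$. Put
$$W_{\mathcal A}=\sum_{q\in\mathcal A}N(q)\psi(q)^d,\qquad f_{\mathcal A}=\sum_{q\in\mathcal A}\sum_{x\in\Omega_q}\mathbf 1_{B(x,\psi(q))}.$$
With normalized surface measure, $\int f_{\mathcal A}\asymp W_{\mathcal A}\le1$. By (1) and (2),
$$W_{\mathcal A}\ll\Lambda^d(|\mathcal A|/Q)^{1/2}.\tag{3}$$

Take blocks $\mathcal A,\mathcal B$ with parameters $(Q,\Lambda,W)$ and $(Q',\Lambda',W')$, where $Q\le Q'$. Apply Theorem 2 with $r=2\max(\Lambda/Q,\Lambda'/Q')$. Then
$$T=16\max(\Lambda^2Q'/Q,\ \Lambda'^2Q/Q')\ge\Lambda\Lambda'.$$
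Two caps meet in a set of measure $O(\min(\Lambda/Q,\Lambda'/Q')^d)$, so
$$\int f_{\mathcal A}f_{\mathcal B}\ll\mathbf 1_{\mathcal A=\mathcal B}W+WW'+\mathbf 1_{T\ge2}\,WW'H^\varepsilon T^{-c}.\tag{4}$$

By (3) and $Q'/Q\le T\Lambda^{-2}$,
$$H\ll T^2\Lambda^{2d-2}\Lambda'^{2d}(WW')^{-2}\le T^{2d+2}(WW')^{-2}.$$
Take $\varepsilon=c/(4d+4)$. The last term of (4) is then $\ll\mathbf 1_{T\ge2}(WW')^{3/4}T^{-c/2}$. With $\tilde\Lambda=\min(\Lambda,1/\Lambda)$, this is
$$\ll k(\mathcal A,\mathcal B)\sqrt{WW'},\qquad k(\mathcal A,\mathcal B)=\mathbf 1_{T\ge2}\,T^{-c/4}(\tilde\Lambda\tilde\Lambda')^{c/4}.$$
Here we used (3) if all $\Lambda\le1$, and $T\ge\Lambda\Lambda'$ otherwise.

The kernel $k$ is symmetric. Its row sums are bounded, because for fixed $Q,\Lambda,\Lambda'$ each power of two $T$ arises from at most two values of $Q'$. Using $2\sqrt{WW'}\le W+W'$, we obtain for every finite family of blocks
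$$\Big\|\sum f_{\mathcal A}\Big\|_2^2\ll\Big(\sum W_{\mathcal A}\Big)^2+\sum W_{\mathcal A}.$$

For each $j$, choose a finite family of blocks with $Q\ge j$ and $\sum W_{\mathcal A}\ge1$. Let $f_j$ be the sum of its functions $f_{\mathcal A}$, normalized to have integral 1. Then $\|f_j\|_2\ll1$. By Lemma 3 and $\psi\to0$, we have $\int f_jP\to0$ for every spherical harmonic $P$ of positive degree. Hence $f_j\to1$ weakly in $L^2$.

Let $Z_m$ be the set of points lying in no cap of height at least $m$. Then $\int_{Z_m}f_j=0$ for $j\ge m$, so $Z_m$ has measure zero. The complement of $E(\psi)$ is $\bigcup_mZ_m$. ∎

## 4. Preparations for Theorem 2

If $x=\mathbf a/q\ne y=\mathbf b/q'$, then $qq'-\mathbf a\cdot\mathbf b=\tfrac12qq'|x-y|^2$ is a positive integer. For a pair counted by $\mathcal P$ it is less than $T/2$. So we may assume $T\ge2$. Then
$$H\ge T,\qquad H\ge\Delta^{-1},\qquad H\ge Q'/Q,\qquad X/H\le|\mathcal A||\mathcal B|/T.$$
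We may also assume that $\varepsilon$ is small and $X$ is large. By (1) and (2), it suffices to prove
$$\mathcal P\ll r^dX^{d-1}\Big(\sum_{q\in\mathcal A,\ q'\in\mathcal B}s(q)s(q')+|\mathcal A||\mathcal B|H^{5\varepsilon}T^{-c}\Big).\tag{5}$$

Let $\mathcal O$ be the ring of Hurwitz quaternions, with norm $\operatorname{nr}$. Its right ideals are principal, and it has at most $24\sigma(g)$ elements of norm $g$ [CS].

**Lemma 4.** *For non-zero $\alpha,\beta\in\mathcal O$, write $\alpha\mathcal O+\beta\mathcal O=\delta\mathcal O$, $\alpha=\delta\alpha_1$ and $\beta=\delta\beta_1$. Put $g=\operatorname{nr}\delta$ and $\gamma=\bar\alpha_1\beta_1$. Then*
$$\bar\alpha\beta=g\gamma,\qquad \bar\alpha_1\mathcal O=\gamma\mathcal O+\operatorname{nr}(\alpha_1)\mathcal O.\tag{6}$$
*Given $\operatorname{nr}\alpha$, $g$ and $\gamma$, there are $O(\sigma(g))$ pairs $(\alpha,\beta)$.*

*Proof.* Multiplying $\beta_1\mathcal O+\alpha_1\mathcal O=\mathcal O$ on the left by $\bar\alpha_1$ gives the second identity. It determines $\alpha_1$ up to a unit, and then $\gamma$ determines $\beta_1$. It remains to choose $\delta$. ∎

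## 5. Proof of (5) for $d\ge3$

Put $\iota=1$ if $d=3$ and $\iota=0$ if $d\ge4$. For $1\le t\le qq'/2$, let $R(q,q',t)$ count pairs of primitive vectors with $|\mathbf a|=q$, $|\mathbf b|=q'$ and $\mathbf a\cdot\mathbf b=qq'-t$. Their Gram determinant is $D=t(2qq'-t)$. Let $\chi_D$ be the primitive character of $\mathbb Q(\sqrt{-D})$.

**Lemma 5.** *There is a constant $C_0$ such that*
$$R(q,q',t)\ll D^{(d-2)/2}\,V,\qquad V=\Big(\tau\big(\gcd(q^2,q'^2,t)\big)L(1,\chi_D)\Big)^{\iota}\prod_{p\mid D}\Big(1+\frac{C_0}p\Big).$$

*Proof.* For $d=3$, regard $\mathbf a,\mathbf b$ as quaternions and apply Lemma 4. Then $g$ divides $q^2$ and $q'^2$, hence $qq'$. It also divides $2\,\mathbf a\cdot\mathbf b$, hence $2t$. The real part of $2\gamma$ is determined, and its pure part is an integer vector of norm $4D/g^2$. Thus
$$R\ll\sum_{g\mid\gcd(q^2,q'^2,2t)}\sigma(g)\,r_3(4D/g^2),$$
where $r_3$ counts representations by three squares. The formulas of Gauss and Dirichlet give $r_3(m)\ll\sqrt m\,L(1,\chi_m)\prod_{p\mid m}(1+O(1/p))$, and the claim follows.

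Now let $n=d+1\ge5$. The lattice $\mathbb Z^n\cap(\mathbb Q\mathbf a+\mathbb Q\mathbf b)$ has a basis $\mathbf a,\mathbf c$ with $\mathbf b=u\mathbf a+k\mathbf c$, where $0\le u<k$ and $k^2\mid D$. The pair $(k,u)$ determines the Gram matrix $G$ of this basis, and $\det G=D/k^2$.

By Siegel's mass formula for primitive representations [Si], the number of such bases is $\ll(\det G)^{(n-3)/2}\prod_p\alpha_p^*(G)$. Here $\alpha_2^*\ll1$ by Hensel's lemma. For odd $p$, the density $\alpha_p^*$ is $p^{3-2n}$ times the number of independent pairs in $\mathbb F_p^n$ with Gram matrix $G$.

A non-degenerate form in $m\ge3$ variables over $\mathbb F_p$ takes each value $p^{m-1}(1+O(1/p))$ times. For $m\ge4$ and a non-zero value, the relative error is $O(p^{-2})$. Diagonalize $G$ mod $p$ and choose the two vectors in turn, passing to $\mathbf a^\perp/\mathbb F_p\mathbf a$ if $G\equiv0$. This gives $\alpha_p^*=1+O(p^{-2})$ for $p\nmid D$, and $\alpha_p^*\le1+O(1/p)$ always. Finally, $\sum_{k^2\mid D}k\cdot k^{3-n}\le\prod_{p\mid D}(1-1/p)^{-1}$. ∎

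The next lemma uses Turán's second moment method.

**Lemma 6.** *For $p\le z$, let $u_p:\mathbb Z/p\to\mathbb R$ satisfy $u_p\ll1/p$ and $\mathbb Eu_p\ll p^{-2}$. Let $n$ be uniform on an interval of at least $z^3/2$ integers. For $y\ge1$ put $S=\sum_{y<p\le z}u_p(n)$. Then $\Pr(S>1)\ll1/y$, and $e^{4S}$ has mean $O(1)$.*

*Proof.* We may assume $y\le z$. The mean of $u_pu_{p'}$ over the interval is $\mathbb E\,u_pu_{p'}+O(z^{-3})$. So $S^2$ has mean $O(1/y)$, which proves the first claim.

For a small constant $c_0>0$ and large $x$, the primes up to $\exp\exp(c_0x)$ contribute at most $x-1$ to $S$. The first claim, applied to the remaining primes, gives $\Pr(S>x)\ll\exp(-\exp(c_0x))$. ∎

We have $D\le8TX$ and $T(TX)^{(d-2)/2}\asymp r^dX^{d-1}$. So it suffices to bound
$$\Sigma=\sum_{q\in\mathcal A,\ q'\in\mathcal B}\ \frac1T\sum_{t\le\min(T,\,qq'/2)}V$$
by the bracket in (5).

**Exceptional characters ($d=3$).** We use the following consequence of Granville and Soundararajan [GS, Proposition 2.2]. There is $A=A(\varepsilon)\ge1$ such that, with $z=(\log X)^A$, all but $O(X^{\varepsilon/100})$ primitive quadratic characters $\chi'$ of conductor at most $64X^2$ satisfy
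$$L(1,\chi')\ll\prod_{p\le z}(1-\chi'(p)/p)^{-1}.$$
Consider the terms of $\Sigma$ with $\chi_D$ exceptional. Each is $X^{o(1)}$, and has $D=kw^2$ for one of $O(X^{\varepsilon/100})$ squarefree numbers $k$.

Suppose $H>X^{1/20}$, and fix $q,q',k$. The equation $(qq'-t)^2+kw^2=(qq')^2$ has $X^{o(1)}$ solutions. So the exceptional terms contribute $O(|\mathcal A||\mathcal B|H^\varepsilon/T)$.

Suppose $H\le X^{1/20}$, and fix $t,k$. There are $O(\sqrt{TX})$ values of $w$, and each determines $qq'$. So the exceptional terms contribute $O(X^{0.6})=O(X/H)$. Both bounds are acceptable.

**The remaining terms.** For $d\ge4$ take $z=\log X$. Put $u_p=0$ for $p>z$, and otherwise
$$u_p=\frac1p\Big(C_0\mathbf 1_{p\mid D}+\iota\Big(\frac{-D}p\Big)\mathbf 1_{p\nmid2qq'}\Big).$$
This is periodic mod $p$ in $q$, $q'$ and $t$. Its mean over $t$ is $O(p^{-2})$, because $\sum_{t\bmod p}\big(\frac{t(t-2qq')}p\big)=-1$ for $p\nmid2qq'$. If $p\nmid t$, its mean over $q'$ is also $O(p^{-2})$.

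Write $S(y,y')=\sum_{y<p\le y'}u_p$. The primes $p>z$ dividing $D$ contribute a bounded factor to $V$. So every remaining term satisfies
$$V\ll s_*\tau_*\,e^{S(1,\infty)},\qquad s_*=\prod_{p\mid qq'}(1+\iota/p),\qquad \tau_*=\tau\big(\gcd(q^2,q'^2,t)\big)^\iota.$$

First consider the triples $(q,q',t)$ with $S(H^6,\infty)>1$. No prime $p>H^6$ divides $t$. For fixed $q$ and $t$, we may therefore apply Lemma 6 to the full interval $Q'\le q'<2Q'$, whose length is at least $\sqrt X$. We have $\tau_*e^{S(1,H^6)}\ll H^2$, and $s_*^4$ has bounded mean. By Hölder's inequality with exponents $2,4,4$, these triples contribute $\ll XH^2\cdot H^{-3}=X/H$.

For the other triples, Mertens' theorem gives
$$e^{S(1,\infty)}\ll(\log H/\log T)^{O(1)}e^{S(1,T^{1/6})}.$$
Fix $q,q'$. When $d=3$, $\tau_*$ is at most twice the number of $k\le\sqrt T$ dividing $\gcd(q^2,q'^2,t)$. When $d\ge4$, only $k=1$ is needed. For each $k$, write $t=kn$ with $n\le T/k$. Apply Lemma 6 to the primes $p\nmid k$, and bound the others trivially. This gives
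$$\frac{s_*}T\sum_{t\le T}\tau_*e^{S(1,T^{1/6})}\ll s_*\sum_k\frac1k\prod_{p\mid k}e^{O(1/p)}\ll s_*\prod_{p\mid(q,q')}\Big(1+\frac\iota p\Big)=s(q)s(q').$$

If $T\ge H^\varepsilon$, the factor $(\log H/\log T)^{O(1)}$ is bounded. Otherwise it is $O(H^{2\varepsilon}T^{-c})$, and we apply (2). This proves (5) for $d\ge3$. ∎

## 6. Proof of (5) for $d=2$

Now $q$ and $q'$ are odd, and $r^2X\asymp T$. Let $\rho=1*\chi$, which counts the ideals of $\mathbb Z[i]$ of given norm. Let $\mathcal P(q,q')$ be the contribution of the heights $q,q'$ to $\mathcal P$.

### 6.1 Reduction to a divisor sum

Call $(g,l_1,l_2)$ *admissible* for $(q,q')$ if, with $l=l_1l_2$:

- $q=gl_1a$ and $q'=gl_2b$ for integers $a,b$;
- $(l_1,l_2b)=(l_2,l_1a)=1$, and every prime factor of $l$ is $1$ mod $4$;
- $U:=T/(g^2l)\ge1$.

Give the triple the weight $w=\sigma(g)2^{\omega(l)}$.

**Lemma 7.** *We have*
$$\mathcal P(q,q')\ll\sum_{\rm admissible}w\sum_{\substack{1\le t\le\min(U,ab)\\(t,ab)=1}}\rho(t)\rho(4ab-t).\tag{7}$$

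*Proof.* Identify $\mathbb R^3$ with the pure quaternions. Every $x=\mathbf a/q\in\Omega_q$ equals $\alpha i\alpha^{-1}$ for some $\alpha\in\mathcal O$ of norm $q$. Indeed, the primitive quaternion $\mathbf a$ is a product of two factors of norm $q$, uniquely up to unit migration [CS, Chapter 5]. Comparing with $\mathbf a=-\bar{\mathbf a}$ gives $\mathbf a=\alpha\epsilon\bar\alpha$ for a pure unit $\epsilon$, and all pure units are conjugate to $i$ under $\mathcal O^\times$.

Write similarly $y=\beta i\beta^{-1}$, and apply Lemma 4. Put $q_1=q/g$ and $q_2=q'/g$, and write $2\gamma=u+vj$ with $u,v\in\mathbb Z[i]$. Then
$$|u|^2+|v|^2=4q_1q_2,\qquad |x-y|^2=\frac{|i\gamma-\gamma i|^2}{q_1q_2}=\frac{|v|^2}{q_1q_2}.$$
Hence $1\le|v|^2\le\min(T/g^2,q_1q_2)$.

No Gaussian prime $\pi\mid q_1$ divides both $u$ and $v$. Otherwise $\gamma\in\pi\mathcal O$, since $\pi$ has odd norm, and (6) gives $\alpha=\alpha'\bar\pi$ with $\alpha'\in\mathcal O$. Then $x=\alpha'i\alpha'^{-1}$ would have height less than $q$. Since $2\bar\gamma=\bar u-vj$, symmetry shows that no Gaussian prime dividing $q_2$ divides both $\bar u$ and $v$.

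Let $l=(|v|^2,q_1q_2)$, and suppose $p$ divides both $l$ and $q_1$. Choose $\pi\mid p$ with $\pi\mid v$. Then $\pi\nmid u$, so $\bar\pi\mid u$, so $\bar\pi\nmid v$. Thus $p$ splits. Also $p\nmid q_2$, because $\pi$ divides $\bar u$ and $v$. Given $|u|^2$ and $|v|^2$, the $p$-parts of the ideals $(u)$ and $(v)$ are determined by the choice of $\pi$. The same holds with $q_1$ and $q_2$ exchanged.

So $(g,(l,q_1),(l,q_2))$ is admissible, and $t=|v|^2/l$ is coprime to $ab$. There are at most $16\cdot2^{\omega(l)}\rho(t)\rho(4ab-t)$ pairs $(u,v)$ with these data. Lemma 4 completes the proof. ∎

Put $\kappa(m)=\exp\big(-\sum_{p\mid m}(1+2\chi(p))/p\big)$. We claim that
$$\sum_{\rm admissible}wU\kappa(ab)\ll T\,s(q)s(q').\tag{8}$$
Without the condition $U\ge1$, the sum is $T$ times a product over $p\mid qq'$. If $p$ divides exactly one of $q,q'$, its factor is
$$1-\frac{1+2\chi(p)}p+\frac{1+\chi(p)}p+O(p^{-2})=1-\frac{\chi(p)}p+O(p^{-2}).$$
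If $p$ divides both, then $p\mid l$ forces $p\mid g$, and the factor is
$$1-\frac{1+2\chi(p)}p+\frac1p+O(p^{-2})=1-\frac{2\chi(p)}p+O(p^{-2}).$$
This proves (8). We also record that
$$wU\ll T(g^2l)^{-1/3},\qquad\text{and hence}\qquad wU^{1-c}\ll T^{1-c}.\tag{9}$$

### 6.2 A periodic majorant for $\rho$

Let $\mathfrak c_f(n)=\sum_{h\bmod f,\,(h,f)=1}e(hn/f)$ be the Ramanujan sum. It is multiplicative in $f$ and satisfies $|\mathfrak c_f(n)|\le(f,n)$. At prime powers,
$$\mathfrak c_{p^v}(n)=p^v\mathbf 1_{p^v\mid n}-p^{v-1}\mathbf 1_{p^{v-1}\mid n}.$$
We also use the elementary bounds, uniform in $n$ and $v\ge1$,
$$\Pr_{a,b}(4ab\equiv n\bmod p^v)\ll vp^{-v},\qquad \Pr_{\mathbf z\in\widehat{\mathbb Z}^2}(|\mathbf z|^2\equiv n\bmod p^v)\ll vp^{-v}.\tag{10}$$

The next construction combines Erdős's splitting of an integer by the sizes of its prime factors with Selberg's squared weights. Majorants of this kind appear in Matthiesen [M].

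**Lemma 8.** *Fix $0<\theta\le1/100$. There is a function $\nu=\sum_{f\le X^\theta}\hat\nu(f)\mathfrak c_f$ on $\mathbb Z$, with real coefficients and $\nu\ge0$, such that:*

(a) *$\rho(n)\le\nu(n)$ for $1\le n\le16X$;*

(b) *$\hat\nu(f)\ll_\delta f^{-1+\delta}$ for every $\delta>0$;*

(c) *$\mathbb E_{\mathbf z}\,\mathbf 1_{(|\mathbf z|^2,m)=1}\,\nu(4m-|\mathbf z|^2)\ll\kappa(m)$ for odd $1\le m\le4X$.*

*Proof.* Put $Y=X^{\theta/6}$, $Y_j=Y^{2^{-j}}$ and $B=2^{12/\theta}$. Write $\sqrt\rho=1*\lambda$, so that $\lambda$ is multiplicative and $|\lambda|\le1$. Fix a smooth real function $G$, supported in $[-1,2]$ and equal to 1 on $[0,1]$. Define $L_0=1$ and
$$P_j(n)=\sum_{\substack{k\mid n\\p\mid k\Rightarrow p\le Y_j}}\lambda(k)G\Big(\frac{\log k}{\log Y}\Big),\qquad L_j(n)=\frac2{\log Y}\sum_{\substack{p\mid n\\p\le Y_{j-1}}}\log p\quad(j\ge1).$$
With $\tau_0=\max_{n\le16X}\tau(n)=X^{o(1)}$, set
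$$\nu(n)=\sum_{j\ge0,\ Y_j\ge\sqrt2}B^{2^j}P_j(n)^2L_j(n)^{2^j}+\tau_0\sum_{Y^{1/4}<k\le Y^{5/4}}\mathbf 1_{k^2\mid n}.\tag{11}$$
This function is non-negative. It is a linear combination of the functions $\mathbf 1_{k\mid n}=k^{-1}\sum_{f\mid k}\mathfrak c_f(n)$ with $k\le Y^6$, so it has the required form.

*Proof of (a).* We may assume that the last sum in (11) vanishes at $n$. Let $n_j$ be the $Y_j$-smooth part of $n$. The largest square dividing $n_0$ is at most $Y^{1/2}$. Otherwise, removing primes from its square root one at a time would produce a term of that sum. So $n_0$ is at most $Y^{1/2}$ times its radical.

Let $j$ be minimal with $n_j\le Y$. Then $P_j(n)^2=\rho(n_j)$ and $\rho(n/n_j)\le\tau(n/n_j)\le B^{2^j}$. If $j\ge1$, then $n_{j-1}>Y$, so $Y_j\ge\sqrt2$ and $L_j(n)>1$. Thus the $j$th term of (11) is at least $\rho(n)$.

*A product expansion.* Fix $j$ and put $J=2^j$. Write $G(x)=\int\hat G(\xi)e^{i\xi x}d\xi$, where $\hat G$ decays rapidly. For $j\ge1$, use Cauchy's formula
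$$L_j^J=\frac{J!}{(2BJ)^J}\int_0^1\exp\big(2BJe(\phi)L_j\big)e(-J\phi)\,d\phi.$$
These express the $j$th term of (11) as an integral of multiplicative functions $h$, with weight $O(2^{-J}|\hat G(\xi)\hat G(\xi')|)\,d\xi\,d\xi'\,d\phi$.

Each $h$ satisfies $h(p^v)\ll(v+1)^2$, and $h(p^v)=1$ for $p>Y_j^2$. For $p\le Y_j$,
$$h(p)=\big(1+\lambda(p)p^{i\xi/\log Y}\big)\big(1+\lambda(p)p^{i\xi'/\log Y}\big)\,p^{4Be(\phi)/\log Y_j},$$
with the last factor omitted if $j=0$. With $\Xi=2+|\xi|+|\xi'|$, this equals $1+\chi(p)+O(\min(1,\Xi\log p/\log Y_j))$. By Mertens' theorems,
$$\sum_p\frac{|h(p)-1-\chi(p)\mathbf 1_{p\le Y_j}|}p\ll\log\Xi.\tag{12}$$
Recall also that $\sum_{p\le y}\chi(p)/p$ is bounded.

*Proof of (b).* We have $\hat\nu(f)=\mathbb E\,\nu(n)e(-n/f)$. Taking the Euler product and using (12),
$$\mathbb E\,h(n)e(-n/f)=\sum_{k:\,f\mid k}\frac{(h*\mu)(k)}k\ll\Xi^{O(1)}f^{-1+\delta}.$$
Integrate this and sum over $j$. The last sum in (11) contributes $\ll\sum_{k:\,f\mid k^2}k^{-2+\delta}\ll f^{-1+\delta}$.

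*Proof of (c).* With $h$ in place of $\nu$, the mean is a product of local means. At $p\nmid2m$, the congruence $|\mathbf z|^2\equiv4m\pmod p$ has $p-\chi(p)$ solutions. By (10), the local mean is $1+(h(p)-1)/p+O(p^{-2})$. At $p\mid m$ it is $(1-1/p)(1-\chi(p)/p)$, and at $2$ it is $O(1)$.

By (12) and $\sum_{Y_j<p\le4X}1/p\le\log J+O(1)$, the product is $\ll\Xi^{O(1)}J\kappa(m)$. Again integrate and sum over $j$. By (10), the last sum in (11) contributes $\ll X^{o(1)}Y^{-1/4}\ll\kappa(m)$. ∎

We write $\nu_{\le F}$, $\nu_{(F,M]}$ and $\nu_{>M}$ for the parts of $\sum\hat\nu(f)\mathfrak c_f$ with $f$ in the indicated range.

### 6.3 Small, intermediate and large moduli

Let $\tau_T(m)$ count the divisors of $m$ that are at most $T$. Put
$$\Theta(m)=\tau_T(m)\prod_{p\mid m}(1+C_1p^{-1/3}),$$
where $C_1$ is a large absolute constant. Throughout, $1\le U\le T$, $F=U^{1/20}$ and $M=H^{60}$.

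**Lemma 9.** *For odd $1\le m\le4X$,*
$$\sum_{t\le U,\ (t,m)=1}\rho(t)\,\nu_{\le F}(4m-t)\ll U\kappa(m)+U^{1-c}\Theta(m).$$

*Proof.* Insert $\sum_{k\mid(t,m)}\mu(k)$. Since $\nu_{\le F}\ll F^{1+o(1)}$, the terms with $k>F^2$ contribute $\ll\tau_T(m)U^{1+o(1)}/F$.

For $k\le F^2$, write $t=|\mathbf z|^2$ and split $\mathbf z\in\mathbb Z^2$ into classes mod $kf$. Each class has $\pi U/(kf)^2+O(\sqrt U/(kf))$ non-zero points in the disc $|\mathbf z|^2\le U$. Up to an error $O(F^7\sqrt U)$, these terms give
$$\frac{\pi U}4\sum_{k\mid m,\ k\le F^2}\ \sum_{f\le F}\mu(k)\hat\nu(f)I(k,f),\qquad I(k,f)=\mathbb E\,\mathbf 1_{k\mid|\mathbf z|^2}\,\mathfrak c_f(4m-|\mathbf z|^2).$$
Without the size restrictions, the double sum is the mean in Lemma 8(c). The terms added in this way have $kf>F$, so they total
$$\ll F^{-1/4}\sum_{k\mid m}\sum_{f\ge1}\mu^2(k)\,k^{1/4}f^{-0.74}|I(k,f)|.$$

The mean $I(k,f)$ factors over primes. If $p^v\|f$ with $v\ge1$, the local factor is $O(v)$ by (10). It equals $-\chi(p)/p$ if $v=1$ and $p\nmid2m$. If $p\mid k$ and $p\nmid f$, it is $O(1/p)$. So the last double sum has Euler factors $1+O(p^{-1.48})$ for $p\nmid2m$, and $1+O(p^{-0.49})$ for $p\mid2m$. It is therefore $O(\Theta(m))$, and $F^{-1/4}\le U^{-c}$. ∎

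The next proof uses the moment method of Montgomery and Vaughan [MV].

**Lemma 10.** *Fix an even integer $K\ge2$, and suppose $Q\ge M^{2K}$. For $k\ge1$ put*
$$\Phi(n)=\Phi_{U,k}(n)=\frac1U\sum_{t\le U,\ k\mid t}\rho(t)\,\nu_{(F,M]}(n-t).$$
*Then $\sum_{a\le2Q,\ b\le2Q'}\Phi(4ab)^K\ll XHF^{-K/2}$.*

*Proof.* Write $\Phi=\sum_{F<f\le M}\phi_f$, where $\phi_f$ is the term containing $\mathfrak c_f$. Lemma 8(b) and the bound $\sum_{n\bmod f}|\mathfrak c_f(n)|\le f\tau(f)$ give
$$\sum_{n\bmod f}|\phi_f(n)|\ll H^{o(1)},\qquad \max|\phi_f|\ll H^{o(1)}\Big(\frac1f+\frac1U\Big)\ll\frac{H^{o(1)}}F.$$
So $\|\phi_f\|^2:=\sum_{n\bmod f}|\phi_f(n)|^2\ll H^{o(1)}/F$.

Take $f_1,\dots,f_{2K}$ with least common multiple $L$. The frequencies of $\phi_f$ have exact denominator $f$. Hence $\mathbb E\prod\phi_{f_i}=0$ unless every prime power dividing $L$ divides at least two of the $f_i$.

In that case, describe $n\bmod L$ by its base-$p$ digits for $p\mid L$. Every digit occurs in at least two factors. Sum over one digit at a time, using $\sum\prod_{i\in I}|g_i|\le\prod_{i\in I}(\sum|g_i|^2)^{1/2}$ for $|I|\ge2$. This yields $|\mathbb E\prod\phi_{f_i}|\le L^{-1}\prod\|\phi_{f_i}\|$. Since $\sum_{f_i\le M}1/L\ll(\log H)^{O(1)}$, we get
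$$\mathbb E\,\Phi^{2K}\ll H^{o(1)}F^{-K}.$$

On $\prod_{p\le M}\mathbb Z_p$, the distribution of $4ab$ has density at most $4\prod_{p\le M}(v_p(n)+1)$. This density has $L^2$ norm $\ll(\log H)^{O(1)}$. By Cauchy–Schwarz, $\mathbb E_{a,b}\Phi(4ab)^K\ll H^{o(1)}F^{-K/2}$.

Finally, $\Phi^K$ is a sum of at most $M^K$ terms, each of period at most $M^K$ and size $\ll H^{o(1)}F^{-K}$. So its mean over the box differs from its complete mean by $O(M^{2K}Q^{-1}H^{o(1)}F^{-K})$. ∎

**Lemma 11.** *Suppose $Q\ge X^{2/5}$. For $t\ge1$ and any sets of integers $\mathcal A'\subset[1,2Q]$ and $\mathcal B'\subset[1,2Q']$,*
$$\sum_{a\in\mathcal A',\ b\in\mathcal B'}\nu_{>M}(4ab-t)\ll X\big(t^{1/4}M^{-1/16}+X^{-1/16}\big).$$

*Proof.* Two applications of Cauchy–Schwarz bound the sum by $4X\Gamma^{1/4}$. Here $\Gamma$ is the mean of $\prod_{i,j=1}^2\nu_{>M}(n_{ij})$, with $n_{ij}=4a_ib_j-t$, over $a_1,a_2\le2Q$ and $b_1,b_2\le2Q'$.

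Expand into Ramanujan sums with moduli $M<f_{ij}\le X^{1/100}$. There are at most $X^{0.04}$ terms, each of period at most $X^{0.04}$ and size $X^{o(1)}$. So replacing $\Gamma$ by the complete mean costs $O(X^{-1/4})$.

Complete means factor over primes. For exponents $v_{ij}\ge0$ with maximum $v\ge1$, put
$$I_p=\mathbb E\prod_{i,j}p^{-v_{ij}}\mathfrak c_{p^{v_{ij}}}(n_{ij}).$$
Every factor has modulus at most 1, so (10) gives $I_p\ll vp^{-v}$.

If $v=1$ and $p\nmid2t$, then $I_p\ll p^{-2}$. Indeed, each non-trivial factor is $\mathbf 1_{p\mid n_{ij}}-1/p$ and has mean $-p^{-2}$. Moreover, any two of the events $p\mid n_{ij}$ have joint probability at most $p^{-2}$.

Now use $\hat\nu(f)\ll f^{-0.99}$, and insert the factor $(\operatorname{lcm}(f_{ij})/M)^{1/4}\ge1$. The complete mean is
$$\ll M^{-1/4}\prod_p\Big(1+\sum_{(v_{ij})\ne0}p^{0.29v}|I_p|\Big).$$
The factors are $1+O(p^{-1.42})$ for $p\nmid2t$, and $O(1)$ for $p\mid2t$. So the product is $O(t)$. ∎

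### 6.4 End of the proof

Fix an even $K\ge131/\varepsilon$. Put $\eta=1/(400K)$, and take $\nu$ from Lemma 8 with $\theta=\varepsilon\eta/100$. A pair $(q,q')$ has at most $\Theta(qq')^3$ admissible triples, and $\Theta(ab)\le\Theta(qq')$ for each of them.

**Case 1: $H>X^\eta$.** Here every factor $X^{o(1)}$ is $O(H^\varepsilon)$. If $T\le X^{\varepsilon\eta}$, then (7), (9) and the divisor bound give $\mathcal P(q,q')\ll TX^{o(1)}\ll H^{2\varepsilon}$, which suffices.

Suppose $T>X^{\varepsilon\eta}$. By (9), the triples with $U<\sqrt T$ contribute $\ll T^{5/6}X^{o(1)}$ to (7). For the others, $F\ge T^{1/40}\ge X^\theta$, so $\nu=\nu_{\le F}$. Lemma 8(a), Lemma 9, (8) and (9) give
$$\mathcal P(q,q')\ll T\,s(q)s(q')+T^{1-c}H^\varepsilon.$$
This proves (5) in Case 1.

**Case 2: $H\le X^\eta$.** Now $Q^2\ge X/H$, so $Q\ge X^{2/5}\ge M^{2K}$. In (7), replace $\rho(4ab-t)$ by $\nu(4ab-t)$. Since $\nu\ge0$, we may then drop the condition $t\le ab$. Sum over $q\in\mathcal A$ and $q'\in\mathcal B$, and split
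$$\nu=\nu_{\le F}+\nu_{(F,M]}+\nu_{>M}.$$
The sum of $w\rho(t)$ over all possible $(g,l_1,l_2,t)$ is $O(T^2)$.

For fixed $(g,l_1,l_2,t)$, the conditions on $(a,b)$ separate into conditions on $a$ and conditions on $b$. By Lemma 11, the total contribution of $\nu_{>M}$ is
$$\ll T^2X\big(H^{-7/2}+X^{-1/16}\big)\ll X/H.$$

Call $(q,q')$ *bad* if $\Theta(qq')>H^\varepsilon$, or if $|\Phi_{U,k}(4ab)|>H^\varepsilon F^{-1/2}$ for some admissible triple and some $k\le T$. We have $\Theta(qq')\le\Theta(q)\Theta(q')$. Every fixed moment of $\Theta$ over an interval $[1,x]$ is $\ll(\log H)^{O(1)}$, by §2 and the bound
$$\frac1x\sum_{q\le x}\tau_T(q)^n\le\sum_{k_1,\dots,k_n\le T}\frac1{\operatorname{lcm}(k_1,\dots,k_n)}.$$
There are at most $T^4$ choices of $(g,l_1,l_2,k)$. So Markov's inequality and Lemma 10 show that there are $O(XH^{-126})$ bad pairs.

For each bad pair, $\nu_{\le M}$ contributes $O(T^2M^2)=O(H^{122})$. The total over bad pairs is $O(X/H)$.

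Finally, let $(q,q')$ be a pair that is not bad. For each admissible triple, the contribution of $\nu_{(F,M]}$ is
$$wU\sum_{k\mid ab,\ k\le U}\mu(k)\Phi_{U,k}(4ab)\ll wU^{1-c}H^{2\varepsilon}.$$
The contribution of $\nu_{\le F}$ is bounded by Lemma 9. Summing over the triples with (8) and (9), the pair contributes
$$\ll T\,s(q)s(q')+T^{1-c}H^{5\varepsilon}.$$
Since $X/H\le|\mathcal A||\mathcal B|$, this proves (5). Theorems 2 and 1 follow. ∎
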